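\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linktoc=all,linkcolor=black}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\med}{med}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
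\newcommand{\cP}{\mathcal{P}}

\title[Bi-exactness and cubulated groups]{Bi-exactness and the coarse geometry of cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which groups acting properly and cocompactly on CAT(0) cube complexes are bi-exact. Such a group is bi-exact if and only if it contains no quasi-isometrically embedded copy of $\FF_2\times\ZZ$. In particular, bi-exactness is a quasi-isometry invariant among these groups. Along the way we give a quasi-isometry invariant condition that implies bi-exactness for any finitely generated exact group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group. We say that $\Gamma$ has \textbf{property (S)} if there is a map $\mu\colon\Gamma\to\Prob(\Gamma)$ such that, for all $s,t\in\Gamma$,
\[
\|\mu(sgt)-s.\mu(g)\|_1\longrightarrow 0\qquad\text{as } g\to\infty .
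\]
The group is \textbf{bi-exact}, or in Ozawa's class $\mathcal S$, if it is exact and has property (S). This is the hypothesis under which Ozawa proved that the von Neumann algebra $L(\Gamma)$ is solid \cite{OzSolid,BO}. It holds for amenable groups, for hyperbolic groups, and for groups hyperbolic relative to amenable subgroups \cite{OzRel}. It fails for every group with a subgroup isomorphic to $\FF_2\times\ZZ$.

Call a group \textbf{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. We consider the problem of deciding which cubulated groups are bi-exact. The closest earlier results are algebraic dichotomies. Borst and Caspers \cite{BC} showed that a right-angled Coxeter group either contains $\FF_2\times\ZZ$ or has a strongly solid von Neumann algebra. Blufstein, Goldman and Oyakawa \cite{BGO} extended this to all Coxeter groups and to virtually compact special groups.

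For general cubulated groups, the presence of this subgroup does not decide bi-exactness. There are cocompact lattices in products of two trees in which every nontrivial element has abelian centralizer \cite{Rat}. They are measure equivalent to $\FF_2\times\FF_2$, so by a theorem of Sako \cite{Sako} they are not bi-exact. We show that the dividing line is coarse geometric.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:introMain}
A cubulated group $\Gamma$ is bi-exact if and only if there is no quasi-isometric embedding of $\FF_2\times\ZZ$ into $\Gamma$.
\end{theorem}

The embedding is not required to be a homomorphism, and no subgroup is assumed to preserve its image. The statement is false for general groups, since $\FF_2\times\ZZ$ embeds quasi-isometrically into the amenable group $(\ZZ/2\wr\ZZ)\times\ZZ$.

The proof goes through a number $h$, the exponential growth rate of the parallel sets of long segments in the cube complex. Property (S) provides an invariant way to choose a few preferred directions at each point of each such parallel set. So does the absence of a copy of $\FF_2\times\ZZ$. A mass transport argument shows that any such choice forces $h\le\frac34h$, and hence $h=0$.

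To pass from $h=0$ back to bi-exactness we prove a criterion that does not involve cube complexes. Roughly speaking, a graph has \textbf{subexponential cuts} if the paths of length $O(r)$ between two balls of radius $\delta r$, with centers at distance $r$, can all be blocked by $e^{o(r)}$ vertices (see Definition \ref{def:cuts}).

\begin{theorem}[see Theorem \ref{thm:cuts}]\label{thm:introCuts}
A finitely generated group with subexponential cuts has property (S). If it is also exact, then it is bi-exact.
\end{theorem}

Having subexponential cuts is inherited under quasi-isometric embeddings, and for cubulated groups it turns out to be equivalent to bi-exactness. This gives the following.

\begin{corollary}\label{cor:introQI}
Bi-exactness is a quasi-isometry invariant among cubulated groups. Moreover, every finitely generated group that embeds quasi-isometrically into a bi-exact cubulated group is bi-exact.
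\end{corollary}

\medskip\noindent
\textbf{Additional motivation.}
Exactness is a coarse invariant. Bi-exactness is invariant under measure equivalence \cite{Sako} and under isomorphism of group von Neumann algebras \cite{DP}, and it can be expressed as amenability of the action on the Higson corona \cite{Engel}. Its definition uses left and right translations together, however, and to our knowledge it is not known whether it is a quasi-isometry invariant. Corollary \ref{cor:introQI} settles this for cubulated groups. We do not settle it for all finitely generated groups. Section \ref{sec:questions} records consequences for von Neumann algebras and the questions that remain.

\section{Preliminaries}\label{sec:prelims}

Graphs are infinite, connected and of bounded degree. We identify a graph with its vertex set, equipped with the path metric $d$, and write $B(x,n)$ for the closed ball of radius $n$. The $3$-regular tree is denoted by $T$, so that the Cartesian product $T\times\ZZ$ is quasi-isometric to $\FF_2\times\ZZ$. Our results are trivial for finite groups, and we assume that $\Gamma$ is infinite.

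\subsection{Bi-exact groups}

We refer to \cite[Chapters 5 and 15]{BO} for exactness and bi-exactness. We need two facts about exactness. First, cubulated groups are exact \cite{CN}. Second, a finitely generated group that embeds quasi-isometrically into a finitely generated exact group is exact, because exactness is equivalent to Yu's property A \cite[Chapter 5]{BO}.

It is convenient to use a two-variable form of property (S). Let $G$ be a graph and $Y$ a countable set. A map $\nu\colon G\times G\to\Prob(Y)$ is \textbf{slowly varying} if for every $n$,
\[
\sup\big\{\|\nu(x,y)-\nu(x',y')\|_1: d(x,y)\ge r,\ d(x,x')\le n,\ d(y,y')\le n\big\}\longrightarrow0
\]
as $r\to\infty$. By the triangle inequality it suffices to check this for $d(x,x')+d(y,y')\le1$.

\begin{lemma}\label{lem:S}
A finitely generated group $\Gamma$, with a left-invariant word metric, has property (S) if and only if there is a $\Gamma$-equivariant slowly varying map $\Gamma\times\Gamma\to\Prob(\Gamma)$. In that case, if $\Gamma$ acts properly and cocompactly on a graph $X$, there is a $\Gamma$-equivariant slowly varying map $X\times X\to\Prob(X)$.
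\end{lemma}

\begin{proof}
Maps $\mu\colon\Gamma\to\Prob(\Gamma)$ correspond to equivariant maps $\nu$ by $\nu(g,k)=g.\mu(g^{-1}k)$, and
\[
\|\nu(gs^{-1},kt)-\nu(g,k)\|_1=\|\mu(sg^{-1}kt)-s.\mu(g^{-1}k)\|_1 .
\]
This proves the first statement.

For the second, fix $o\in X$ and choose $R$ so that the finite sets $S(x)=\{g:d(g.o,x)\le R\}$ are all nonempty. Average $\nu(g,k)$ over $(g,k)\in S(x)\times S(y)$ and push the result forward by the orbit map $g\mapsto g.o$. The resulting map is equivariant. It is slowly varying because the orbit map is a quasi-isometry.
\end{proof}

\subsection{CAT(0) cube complexes}

From now on $X$ denotes the $1$-skeleton of a CAT(0) cube complex of dimension $D$ on which $\Gamma$ acts properly and cocompactly by automorphisms. Each hyperplane splits the vertices into two \textbf{half-spaces} $\hh$ and $\hh^c$. Two half-spaces $\hh,\kk$ \textbf{cross} if each of $\hh,\hh^c$ meets each of $\kk,\kk^c$. A \textbf{facing triple} is a set of three pairwise disjoint half-spaces. We write $[x,y]$ for the union of all geodesics from $x$ to $y$, and
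\[
H(x,y)\coloneqq\{\hh: x\notin\hh,\ y\in\hh\}.
\]
We use the following standard facts \cite{Sageev,Roller,Chepoi}.
\begin{itemize}
\item[(C1)] We have $d(x,y)=|H(x,y)|$. A vertex belongs to $[x,y]$ if and only if it lies in every half-space containing both $x$ and $y$.
\item[(C2)] Any three vertices have a \textbf{median} $\med(x,y,z)$, which lies in a half-space exactly when at least two of $x,y,z$ do.
\item[(C3)] A family of pairwise crossing half-spaces has at most $D$ members.
\item[(C4)] If $A$ is a half-space, each vertex $x$ has a unique nearest point $\pi_A(x)\in A$. A hyperplane separates $x$ from $\pi_A(x)$ if and only if it separates $x$ from all of $A$.
\item[(C5)] If $U\subseteq H(x,y)$ is upward closed in $H(x,y)$ with respect to inclusion, then $U=H(x,m)$ for a unique $m\in[x,y]$.
\end{itemize}

\subsection{Mass transport}

Let $Z$ be a $\Gamma$-set with finite stabilizers and finitely many orbits. For every diagonally invariant function $k\colon Z\times Z\to[0,\infty)$ we have the \textbf{Mass Transport Principle} (see \cite{BLPS})
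\begin{equation}\label{eq:mtp}
\sum_{\sigma\in\Gamma\backslash Z}\frac1{|\Gamma_\sigma|}\sum_{\tau\in Z}k(\sigma,\tau)=\sum_{\sigma\in\Gamma\backslash Z}\frac1{|\Gamma_\sigma|}\sum_{\tau\in Z}k(\tau,\sigma).
\end{equation}
Indeed, both sides equal the sum of $k(\sigma,\tau)/|\Gamma_\sigma\cap\Gamma_\tau|$ over the orbits in $Z\times Z$. We use it through the following equivariant form of the familiar bound for the spectral radius of a graph in terms of an orientation.

\begin{lemma}\label{lem:walks}
Let $\to$ be a $\Gamma$-invariant relation on $Z$ with out-degrees at most $a$ and in-degrees at most $b$. There is a constant $C$ with the following property. For every $\sigma_0\in Z$ and $j\ge1$, the number of sequences $\sigma_1,\dots,\sigma_j$ such that $\sigma_{i-1}\to\sigma_i$ or $\sigma_i\to\sigma_{i-1}$ for each $i$ is at most $C(4ab)^{j/2}$.
\end{lemma}

\begin{proof}
Give the finite dimensional space of invariant real functions on $Z$ the inner product $\langle f,g\rangle=\sum_{\sigma\in\Gamma\backslash Z}f(\sigma)g(\sigma)/|\Gamma_\sigma|$, and set $Lf(\sigma)=\sum_{\sigma\to\tau}f(\tau)$. By \eqref{eq:mtp}, the adjoint is $L^*f(\sigma)=\sum_{\tau\to\sigma}f(\tau)$. By Cauchy--Schwarz and \eqref{eq:mtp},
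\[
\|Lf\|^2\le a\sum_{\sigma\in\Gamma\backslash Z}\frac1{|\Gamma_\sigma|}\sum_{\sigma\to\tau}f(\tau)^2\le ab\|f\|^2 .
\]
Hence $\|L+L^*\|\le2\sqrt{ab}$. The number of sequences is at most $((L+L^*)^j\mathbf 1)(\sigma_0)$, which is at most $|\Gamma_{\sigma_0}|^{1/2}\|\mathbf 1\|(2\sqrt{ab})^j$.
\end{proof}

\section{Parallel entropy and cuts}\label{sec:parallel}

In this section we introduce the two geometric conditions used in the proof and show that the first implies the second.

\subsection{Parallel pairs}

For a pair of vertices $\sigma=(\sigma^-,\sigma^+)$ write $H(\sigma)=H(\sigma^-,\sigma^+)$. Let $Z_r$ be the set of pairs with $d(\sigma^-,\sigma^+)=r$. The group $\Gamma$ acts on $Z_r$ with finite stabilizers and finitely many orbits.

\begin{definition}
Two pairs $\sigma,\tau$ are \textbf{parallel} if $H(\sigma)=H(\tau)$. The \textbf{parallel set} of $\sigma$ is
\[
P(\sigma)\coloneqq\{\tau^-:\tau\text{ is parallel to }\sigma\}.
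\]
\end{definition}

The next lemma records the standard product structure of parallel sets.

\begin{lemma}\label{lem:parallel}
Let $\tau,\tau'$ be parallel to $\sigma$. For $u\in[\sigma^-,\sigma^+]$ put $u_\tau=\med(\tau^-,\tau^+,u)$.
\begin{enumerate}
\item For $u,v\in[\sigma^-,\sigma^+]$ we have $d(u_\tau,v_{\tau'})=d(u,v)+d(\tau^-,\tau'^-)$.
\item We have $d(\tau^+,\tau'^+)=d(\tau^-,\tau'^-)$. In particular, a pair parallel to $\sigma$ is determined by its first vertex.
\item For $u\in[\sigma^-,\sigma^+]$ we have $P(\sigma)\subseteq P((\sigma^-,u))$.
\item The set $P(\sigma)$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a hyperplane vertical if it separates $\sigma^-$ from $\sigma^+$. By (C2), the vertex $u_\tau$ is on the same side as $u$ of each vertical hyperplane, and on the same side as $\tau^-$ of every other hyperplane. Only vertical hyperplanes separate $u$ from $v$, and none of them separates $\tau^-$ from $\tau'^-$. This gives (1), and (2) is the case $u=v=\sigma^+$. It also gives $H(\tau^-,u_\tau)=H(\sigma^-,u)$, which proves (3).

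For (4), let $x\in[\tau^-,\tau'^-]$ and put $y=\med(x,\tau^+,\tau'^+)$. Each member of $H(\sigma)$ contains $y$ and not $x$. With respect to a nonvertical hyperplane, $y$ is on the same side as $\med(x,\tau^-,\tau'^-)=x$. So $(x,y)$ is parallel to $\sigma$.
\end{proof}

Define
\[
V_r(n)\coloneqq\max_{\sigma\in Z_r}|P(\sigma)\cap B(\sigma^-,n)|.
\]
Parallel pairs have the same parallel set, so $V_r(n)$ bounds $|P(\sigma)\cap B(x,n)|$ for every $\sigma\in Z_r$ and every $x\in P(\sigma)$. By Lemma \ref{lem:parallel}(3), $V_r(n)$ is nonincreasing in $r$. By Lemma \ref{lem:parallel}(4), $V_r(n+m)\le V_r(n)V_r(m)$. Therefore the limits below exist and are finite.

\begin{definition}
The \textbf{parallel entropy} of $X$ is
\[
h(X)\coloneqq\inf_r h_r,\qquad\text{where}\quad h_r\coloneqq\lim_{n\to\infty}\frac1n\log V_r(n).
\]
\end{definition}

\begin{example}
In a tree, the parallel set of a pair of distinct vertices is a point. In $\ZZ^D$ all parallel sets have polynomial growth. In both cases $h=0$. In $T\times\ZZ$, the parallel set of $((t,0),(t,r))$ is $T\times\{0\}$ for all $r\ge1$, so $h>0$.
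\end{example}

\subsection{Subexponential cuts}

\begin{definition}\label{def:cuts}
Let $G$ be a graph, $\delta>0$ and $K\in\NN$. A \textbf{$(\delta,K)$-cut} for vertices $x,y$ at distance $r$ is a set of vertices meeting every path of length at most $Kr$ from $B(x,\delta r)$ to $B(y,\delta r)$. Let $c_{\delta,K}(r)$ be the least integer such that any two vertices at distance $r$ have a $(\delta,K)$-cut of at most this size. We say that $G$ has \textbf{subexponential cuts} if there is $\delta\in(0,\frac14]$ such that for every $K$,
\[
\frac1r\log c_{\delta,K}(r)\longrightarrow0 .
\]
\end{definition}

This condition is close in spirit to the absence of exponentially many fat bigons, which Hume and Sisto \cite{HS} used to study coarse embeddings into hyperbolic groups.

\begin{example}\label{ex:product}
The graph $T\times\ZZ$ does not have subexponential cuts. A $(\delta,1)$-cut for $(t,0)$ and $(t,r)$ must meet each of the disjoint paths $\{t'\}\times[0,r]$ with $d(t,t')\le\delta r$, and there are at least $2^{\lfloor\delta r\rfloor}$ of them.
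\end{example}

\begin{lemma}\label{lem:QI}
If $G$ embeds quasi-isometrically into a graph $G'$ with subexponential cuts, then $G$ has subexponential cuts.
\end{lemma}

\begin{proof}
Let $f\colon G\to G'$ satisfy $d(u,v)/L-L\le d(f(u),f(v))\le Ld(u,v)+L$ with $L\in\NN$. Let $\delta'$ be the constant for $G'$, put $\delta=\delta'/(4L^2)$, and fix $K$. Let $r=d(x,y)$ and $r'=d(f(x),f(y))$. If $r\ge4L^2/\delta'$, then $r/(2L)\le r'\le2Lr$, and $f$ maps the $\delta r$-balls about $x,y$ into the $\delta'r'$-balls about $f(x),f(y)$.

Given a path of length at most $Kr$ between the former balls, join the images of consecutive vertices by geodesics. This gives a path of length at most $4L^2Kr'$ between the latter balls, which stays within distance $L$ of the image of the original path. So if $C'$ is a $(\delta',4L^2K)$-cut for $f(x),f(y)$, then $\{v:d(f(v),C')\le L\}$ is a $(\delta,K)$-cut for $x,y$. Its size is at most a constant times $|C'|$, since degrees are bounded and the fibers of $f$ have diameter at most $L^2$.
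\end{proof}

In particular, having subexponential cuts is a well defined property of a finitely generated group. The next proof uses the bridge between two disjoint half-spaces; see \cite{CFI} for this notion.

\begin{proposition}\label{prop:entropyCuts}
If $h(X)=0$, then $X$ has subexponential cuts.
\end{proposition}

\begin{proof}
Put $\delta=1/(4D)$. Fix $K,s\in\NN$, and let $x,y$ be at distance $r$, where $r$ is large in terms of $D$, $K$ and $s$.

Any two members of $H(x,y)$ are nested or cross. By (C3) and Dilworth's theorem, $H(x,y)$ contains a chain with at least $r/D$ members. Discard its first $\lfloor\delta r\rfloor$ and last $\lfloor\delta r\rfloor$ members. At least $r/(2D)$ half-spaces remain, and each of them misses $B(x,\delta r)$ and contains $B(y,\delta r)$. Keeping every $s$-th one, we obtain
\[
\kk_0\supsetneq\kk_1\supsetneq\dots\supsetneq\kk_q,\qquad \frac r{4Ds}\le q\le r .
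\]
For $1\le j\le q$ put $A_j=\kk_{j-1}^c$ and $B_j=\kk_j$. Let $H_j$ be the set of half-spaces that contain $B_j$ and miss $A_j$, so that $|H_j|\ge s$. Let $P_j$ be the set of first vertices of pairs $\sigma$ with $H(\sigma)=H_j$.

We claim that every $u\in A_j$ satisfies
\begin{equation}\label{eq:bridge}
d(u,P_j)\le2d(u,B_j).
\end{equation}
Put $b=\pi_{B_j}(u)$ and $a=\pi_{A_j}(b)$, so that $d(a,b)\le d(u,b)=d(u,B_j)$. If $\hh\in H(a,b)$, then $\hh$ misses $A_j$ by (C4). Thus $\hh$ contains $b$ and not $u$, and (C4) shows that it contains $B_j$. So $H(a,b)\subseteq H_j$, and the reverse inclusion is clear. Hence $a\in P_j$, which proves \eqref{eq:bridge}. In particular, $P_j$ is the parallel set of a pair of vertices at distance at least $s$.

Now let $p$ be a path of length at most $Kr$ from $B(x,\delta r)$ to $B(y,\delta r)$, and let $t_j$ be the first time it enters $\kk_j$. Then $1\le t_0\le\dots\le t_q\le Kr$, so $t_j-t_{j-1}\le4DKs$ for some $j$. The vertex $u=p(t_{j-1}-1)$ lies in $A_j$, at distance at most $L\coloneqq4DKs+1$ from $B_j$. By \eqref{eq:bridge}, it is within distance $2L$ of a point of $P_j$. That point lies in $B(x,2Kr)$ because $r$ is large. Consequently the $2L$-neighborhood of
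\[
\bigcup_{j=1}^q\big(P_j\cap B(x,2Kr)\big)
\]
is a $(\delta,K)$-cut for $x,y$.

Each set in this union has diameter at most $4Kr$, and so has at most $V_s(4Kr)$ points. If $\beta$ is the maximal size of a ball of radius $2L$, we get $c_{\delta,K}(r)\le\beta\,r\,V_s(4Kr)$ for all large $r$. Thus
\[
\limsup_{r\to\infty}\frac1r\log c_{\delta,K}(r)\le4Kh_s .
\]
Letting $s\to\infty$ finishes the proof.
\end{proof}

\section{Groups with subexponential cuts}\label{sec:positive}

In this section we prove Theorem \ref{thm:introCuts}. Here is the idea. A small cut between two distant points is not canonical, so it does not directly give an equivariant map. We replace it by the fractional cut of least $\ell^2$-norm, which is unique. This is the extremal metric in the theory of discrete extremal length \cite{Duffin,Cannon}. As the two balls grow, its norm increases, but only by a subexponential factor in total. By uniform convexity the normalized fractional cut is then nearly unchanged at most steps. We conclude by averaging over the radius, a device familiar from proofs of boundary amenability of hyperbolic groups \cite{Adams,Kai}.

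\begin{theorem}\label{thm:cuts}
Let $\Lambda$ be a finitely generated group with subexponential cuts. Then $\Lambda$ has property (S).
\end{theorem}

\begin{proof}
We work in a Cayley graph of $\Lambda$, with $\delta$ as in Definition \ref{def:cuts}. Let $x,y\in\Lambda$ and $r=d(x,y)$. For an integer $m\ge0$, let $\cP_m$ be the family of vertex sets of paths of length at most $r+m$ from $B(x,m)$ to $B(y,m)$. Put
\[
\cA_m\coloneqq\Big\{w\in\ell^2(\Lambda;\mathbb R):\sum_{v\in p}w(v)\ge1\text{ for all }p\in\cP_m\Big\}.
\]
This is a nonempty closed convex set that does not contain $0$. Let $w_m$ be its unique element of least norm, and let $M_m=\|w_m\|_2^2$. Then $\nu_m\coloneqq w_m^2/M_m$ is a probability measure on $\Lambda$. With $N=\lfloor\delta r\rfloor$, define
\[
\nu(x,y)\coloneqq\frac1{N+1}\sum_{m=0}^N\nu_m .
\]
No choices were made, so $\nu$ is equivariant. By Lemma \ref{lem:S} it remains to show that $\nu$ is slowly varying.

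The sequence $(M_m)$ is nondecreasing. A geodesic from $x$ to $y$ belongs to $\cP_0$, so $M_0\ge1/(r+1)$ by Cauchy--Schwarz. The indicator function of a $(\delta,2)$-cut belongs to $\cA_N$, so $M_N\le c_{\delta,2}(r)$. Hence
\begin{equation}\label{eq:ratio}
\log\frac{M_N}{M_0}\le\theta(r)\coloneqq\log\big((r+1)c_{\delta,2}(r)\big)=o(r).
\end{equation}

Suppose that $N\ge2$ and $d(x,x')+d(y,y')\le1$. Use primes for the objects attached to $(x',y')$. For $m\ge1$ we have $\cP_{m-1}\subseteq\cP'_m\subseteq\cP_{m+1}$, and therefore
\[
\cA_{m+1}\subseteq\cA'_m\subseteq\cA_{m-1}.
\]
The first inclusion gives $M'_m\le M_{m+1}$. The second gives $\langle w_{m-1},w'_m\rangle\ge M_{m-1}$, since $w_{m-1}$ is the point of least norm in a convex set containing $w'_m$. So the unit vectors $\xi=w_{m-1}/\|w_{m-1}\|_2$ and $\xi'=w'_m/\|w'_m\|_2$ satisfy
\[
\|\xi-\xi'\|_2^2\le2\bigg(1-\sqrt{\frac{M_{m-1}}{M_{m+1}}}\bigg)\le\log\frac{M_{m+1}}{M_{m-1}} .
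\]
Moreover $\|\nu_{m-1}-\nu'_m\|_1=\|\xi^2-\xi'^2\|_1\le2\|\xi-\xi'\|_2$. By \eqref{eq:ratio}, the sum of the logarithms above over $1\le m\le N-1$ is at most $2\theta(r)$. Cauchy--Schwarz now gives
\[
\sum_{m=1}^{N-1}\|\nu_{m-1}-\nu'_m\|_1\le2\sqrt{2N\theta(r)} .
\]
Since $|N-N'|\le1$, this accounts for all but at most five of the terms in $\sum_{m=0}^N\nu_m$ and $\sum_{m=0}^{N'}\nu'_m$. After normalizing, we obtain
\[
\|\nu(x,y)-\nu(x',y')\|_1\le\frac{2\big(5+2\sqrt{2N\theta(r)}\big)}{N+1}.
\]
The right hand side depends only on $r$ and tends to $0$.
\end{proof}

\section{Bi-exact cubulated groups and products of trees with lines}\label{sec:converse}

The goal of this section is the following theorem, which contains Theorem \ref{thm:introMain}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an infinite group acting properly and cocompactly on a CAT(0) cube complex with $1$-skeleton $X$. The following are equivalent.
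\begin{enumerate}
\item $\Gamma$ is bi-exact.
\item There is no quasi-isometric embedding of $\FF_2\times\ZZ$ into $\Gamma$.
\item $h(X)=0$.
\item $\Gamma$ has subexponential cuts.
\end{enumerate}
\end{theorem}

What remains is to deduce (3) from each of (1) and (2). Both deductions pass through one combinatorial object, which we call a selection. In Section \ref{sec:selections} we show that selections force the parallel entropy to vanish. In Section \ref{sec:fromS} we obtain them from property (S). In Section \ref{sec:trees} we try to build one greedily, and find a tree whenever this fails.

\subsection{Selections force zero entropy}\label{sec:selections}

Write $\sigma\sim_n\tau$ if $\sigma$ and $\tau$ are parallel and $d(\sigma^-,\tau^-)\le n$. We allow $\sigma=\tau$.

\begin{definition}\label{def:selection}
An \textbf{$n$-selection} on $Z_r$ is a $\Gamma$-equivariant assignment, to each $\sigma\in Z_r$, of a family $\cF(\sigma)$ of half-spaces not containing $\sigma^-$, such that
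\begin{itemize}
\item[(i)] $\cF(\sigma)$ contains no facing triple, and
\item[(ii)] if $\sigma\sim_n\tau$ and $\hh\in H(\sigma^-,\tau^-)$, then $\hh\in\cF(\sigma)$ or $\hh^c\in\cF(\tau)$.
\end{itemize}
We say that $X$ \textbf{admits selections} if for every $n$ there are arbitrarily large $r$ for which $Z_r$ has an $n$-selection.
\end{definition}

\begin{remark}
Equivariance is the essential requirement. For any base vertex $o$, the assignment $\cF(\sigma)=H(\sigma^-,o)$ satisfies (i) and (ii).
\end{remark}

The polynomial count in the next proof is a variant of the usual bound for the growth of intervals in a finite dimensional cube complex \cite{CR,BCGNW}.

\begin{proposition}\label{prop:selectionEntropy}
If $X$ admits selections, then $h(X)=0$.
\end{proposition}

\begin{proof}
Let $n$ be even and let $\cF$ be an $n$-selection on $Z_r$. Add to $\cF(\sigma)$ every half-space that contains one of its members and does not contain $\sigma^-$. This preserves equivariance and both conditions in Definition \ref{def:selection}. So we may assume that $\cF(\sigma)$ is upward closed among the half-spaces not containing $\sigma^-$.

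Define an invariant relation on $Z_r$ by
\[
\sigma\to\tau\quad\Longleftrightarrow\quad\sigma\sim_n\tau\ \text{ and }\ |H(\sigma^-,\tau^-)\setminus\cF(\sigma)|\le n/2 .
\]
Suppose that $\sigma\sim_n\tau$. The set $H(\sigma^-,\tau^-)$ has at most $n$ members, and by (ii) none of them satisfies both $\hh\notin\cF(\sigma)$ and $\hh^c\notin\cF(\tau)$. Hence $\sigma\to\tau$ or $\tau\to\sigma$.

The in-degrees of $\to$ are at most $V_r(n)$. We claim that the out-degrees are at most
\begin{equation}\label{eq:outdegree}
(n+1)^wV_r(n/2),\qquad\text{where } w=\binom{D+2}2 .
\end{equation}
Fix $\sigma$ and put $x=\sigma^-$. Let $Q$ be the finite set of members of $\cF(\sigma)$ that meet $B(x,n)$, ordered by inclusion. Two incomparable members of $Q$ are disjoint or cross, because neither contains $x$. By (i), (C3) and the Ramsey bound $R(3,D+1)\le w$, every antichain in $Q$ has fewer than $w$ members. Every chain in $Q$ has at most $n$ members by (C1). Dilworth's theorem partitions $Q$ into at most $w$ chains, so $Q$ has at most $(n+1)^w$ upward closed subsets.

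Suppose that $\sigma\to\tau$. The set $U=H(x,\tau^-)\cap\cF(\sigma)$ is an upward closed subset of both $Q$ and $H(x,\tau^-)$. By (C5), $U=H(x,m)$ for a vertex $m\in[x,\tau^-]$, and $m$ is determined by $x$ and $U$. We have $m\in P(\sigma)$ by convexity, and $d(m,\tau^-)\le n/2$ by the definition of $\to$. So for each $U$ there are at most $V_r(n/2)$ possibilities for $\tau^-$, and hence for $\tau$. This proves \eqref{eq:outdegree}.

Since $P(\sigma)$ is convex, every $\tau$ with $\sigma\sim_{jn}\tau$ can be reached from $\sigma$ in $j$ steps of the relation $\sim_n$. Lemma \ref{lem:walks} therefore gives
\[
V_r(jn)\le C\big(4(n+1)^wV_r(n/2)V_r(n)\big)^{j/2},
\]
with $C$ independent of $j$. Taking logarithms, dividing by $j/2$ and letting $j\to\infty$, we find
\begin{equation}\label{eq:key}
2n\,h(X)\le2n\,h_r\le\log\big(4(n+1)^w\big)+\log V_r(n/2)+\log V_r(n).
\end{equation}

Now fix $s$. For each even $n$, the hypothesis provides some $r\ge s$ for which \eqref{eq:key} holds. As $V_r\le V_s$, it follows that
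\[
2n\,h(X)\le\log\big(4(n+1)^w\big)+\log V_s(n/2)+\log V_s(n)
\]
for every even $n$. Dividing by $2n$ and letting $n\to\infty$ gives $h(X)\le\frac34h_s$. Taking the infimum over $s$ gives $h(X)\le\frac34h(X)$, and so $h(X)=0$.
\end{proof}

\subsection{Selections from property (S)}\label{sec:fromS}

As in \cite{CFI}, we use a probability measure to single out the half-spaces of large mass.

\begin{proposition}\label{prop:SSelection}
If $\Gamma$ has property (S), then $X$ admits selections.
\end{proposition}

\begin{proof}
Let $\nu\colon X\times X\to\Prob(X)$ be the equivariant slowly varying map given by Lemma \ref{lem:S}, and put
\[
\cF(\sigma)\coloneqq\{\hh:\sigma^-\notin\hh,\ \nu(\sigma)(\hh)>1/3\}.
\]
This assignment is equivariant and satisfies (i).

Fix $n$. If $\sigma\sim_n\tau$, then also $d(\sigma^+,\tau^+)\le n$ by Lemma \ref{lem:parallel}(2). So for all large $r$, we have $\|\nu(\sigma)-\nu(\tau)\|_1<1/3$ whenever $\sigma\sim_n\tau$ in $Z_r$. For such $\sigma,\tau$, let $\hh\in H(\sigma^-,\tau^-)\setminus\cF(\sigma)$. Then $\nu(\sigma)(\hh)\le1/3$, so $\nu(\tau)(\hh^c)>1/3$ and $\hh^c\in\cF(\tau)$. This is (ii).
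\end{proof}

\subsection{Trees from the absence of selections}\label{sec:trees}

Facing triples are the standard source of branching in cube complexes \cite{CS}. Here we need them at bounded distances from one another, with a bound that does not depend on $r$.

\begin{proposition}\label{prop:tree}
If $X$ does not admit selections, then there is a bi-Lipschitz embedding of $T\times\ZZ$ into $X$.
\end{proposition}

\begin{proof}
There is $n$ such that $Z_r$ has no $n$-selection for all large $r$. Fix such an $r$.

Let $\cE_0$ be the set of triples $(\sigma,\tau,\hh)$ with $\sigma\sim_n\tau$ in $Z_r$ and $\hh\in H(\sigma^-,\tau^-)$. The reverse of such a triple is $(\tau,\sigma,\hh^c)$. For $\cE\subseteq\cE_0$, let $\cE(\sigma)$ be the set of half-spaces that occur in triples of $\cE$ with first entry $\sigma$. Define inductively
\begin{align*}
\cF_i(\sigma)&\coloneqq\{\hh\in\cE_i(\sigma):\hh\text{ belongs to no facing triple contained in }\cE_i(\sigma)\},\\
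\cE_{i+1}&\coloneqq\{(\sigma,\tau,\hh)\in\cE_i:\hh\notin\cF_i(\sigma)\text{ and }\hh^c\notin\cF_i(\tau)\}.
\end{align*}
Each $\cE_i$ is $\Gamma$-invariant and closed under reversal. Since $\cE_0$ has finitely many orbits, the sequence stabilizes at a set $\cE_\infty$.

The family $\cF(\sigma)=\bigcup_i\cF_i(\sigma)$ contains no facing triple. Indeed, given one, let $i$ be least such that $\cF_i(\sigma)$ contains one of its members. Then all three members lie in $\cE_i(\sigma)$, which contradicts the definition of $\cF_i(\sigma)$. If $\cE_\infty$ were empty, then $\cF$ would also satisfy (ii), and would be an $n$-selection. So $\cE_\infty$ is nonempty. Since nothing more is removed from it, every member of $\cE_\infty(\sigma)$ belongs to a facing triple contained in $\cE_\infty(\sigma)$.

Fix a root $t_*\in T$. Working outward from $t_*$, we can therefore choose a pair $\sigma_t\in Z_r$ for each vertex $t$, and a half-space $\hh_{tt'}$ for each oriented edge $(t,t')$, so that
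\begin{itemize}
\item $(\sigma_t,\sigma_{t'},\hh_{tt'})\in\cE_\infty$ and $\hh_{t't}=\hh_{tt'}^c$, and
\item the half-spaces of the three edges leaving any vertex form a facing triple.
\end{itemize}
Let $t_0,\dots,t_k$ be a geodesic in $T$. For $0<i<k$, the half-space $\hh_{t_it_{i+1}}$ is disjoint from $\hh_{t_it_{i-1}}$, so it is contained in $\hh_{t_{i-1}t_i}$. The inclusion is strict, since only the larger one contains $\sigma_{t_i}^-$. We obtain $k$ distinct members of $H(\sigma_{t_0}^-,\sigma_{t_k}^-)$. Thus, for all $t,t'\in T$,
\begin{equation}\label{eq:tree}
d(t,t')\le d(\sigma_t^-,\sigma_{t'}^-)\le n\,d(t,t').
\end{equation}

All the pairs $\sigma_t$ are parallel. Let $\ell(0),\dots,\ell(r)$ be a geodesic from $\sigma_{t_*}^-$ to $\sigma_{t_*}^+$, and for $|i|\le\lfloor r/2\rfloor$ put
\[
f_r(t,i)\coloneqq\med\big(\sigma_t^-,\sigma_t^+,\ell(i+\lfloor r/2\rfloor)\big).
\]
By Lemma \ref{lem:parallel}(1) and \eqref{eq:tree},
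\[
d(t,t')+|i-i'|\le d\big(f_r(t,i),f_r(t',i')\big)\le n\,d(t,t')+|i-i'| .
\]
After composing each $f_r$ with an element of $\Gamma$, we may assume that the vertices $f_r(t_*,0)$ lie in a fixed finite set. As $X$ is locally finite, a subsequence of $(f_r)$ converges pointwise as $r\to\infty$. The limit is defined on all of $T\times\ZZ$ and satisfies the same inequalities.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The graph $X$ is quasi-isometric to $\Gamma$. If (1) holds, then $X$ admits selections by Proposition \ref{prop:SSelection}. If (2) holds, then $X$ admits selections by Proposition \ref{prop:tree}. In either case Proposition \ref{prop:selectionEntropy} gives (3).

Condition (3) implies (4) by Proposition \ref{prop:entropyCuts} and Lemma \ref{lem:QI}.

Finally, assume (4). Then $\Gamma$ has property (S) by Theorem \ref{thm:cuts} and is exact by \cite{CN}, so (1) holds. Example \ref{ex:product} and Lemma \ref{lem:QI} give (2).
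\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:introQI}]
Suppose that $\Lambda$ embeds quasi-isometrically into a bi-exact cubulated group. Then $\Lambda$ is exact, and it has subexponential cuts by Theorem \ref{thm:main} and Lemma \ref{lem:QI}. By Theorem \ref{thm:cuts} it is bi-exact. This proves the second statement, which implies the first.
\end{proof}

\section{Von Neumann algebras and questions}\label{sec:questions}

Theorem \ref{thm:main} shows that a feature of the large scale geometry of a cubulated group is determined by its von Neumann algebra.

\begin{corollary}
Let $\Gamma$ and $\Lambda$ be cubulated groups that are measure equivalent, or that satisfy $L(\Gamma)\cong L(\Lambda)$. Then $\FF_2\times\ZZ$ embeds quasi-isometrically into $\Gamma$ if and only if it embeds quasi-isometrically into $\Lambda$.
\end{corollary}

\begin{proof}
Bi-exactness is invariant under measure equivalence \cite{Sako} and depends only on the group von Neumann algebra \cite{DP}. Apply Theorem \ref{thm:main} to both groups.
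\end{proof}

In the other direction, the geometry gives information about the algebra.

\begin{corollary}
Let $\Gamma$ be a cubulated group in which all nontrivial conjugacy classes are infinite. If $\FF_2\times\ZZ$ does not embed quasi-isometrically into $\Gamma$, then $L(\Gamma)$ is strongly solid.
\end{corollary}

\begin{proof}
The group is bi-exact by Theorem \ref{thm:main} and weakly amenable by \cite{GH,Mizuta}. The factor of a weakly amenable bi-exact group is strongly solid \cite{ChS,PV}.
\end{proof}

Theorem \ref{thm:cuts} applies to any finitely generated group, whereas Proposition \ref{prop:selectionEntropy} needs an action on a cube complex. For this reason Corollary \ref{cor:introQI} leaves the following open.

\begin{question}
Is bi-exactness a quasi-isometry invariant of all finitely generated groups? In particular, if a bi-exact group is quasi-isometric to a cubulated group $\Gamma$, must $\Gamma$ be bi-exact?
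\end{question}

A CAT(0) group with isolated flats is hyperbolic relative to virtually abelian subgroups \cite{HK}, and is therefore bi-exact \cite{OzRel}. The condition $h(X)=0$ appears weaker than having isolated flats, since it allows parallel sets to branch sparsely. We have no example that separates the two.

\begin{question}
Is every bi-exact cubulated group hyperbolic relative to virtually abelian subgroups?
\end{question}

Conditions (1), (2) and (4) of Theorem \ref{thm:main} make sense without hyperplanes. Our proof, however, uses that a pair parallel to a given one is determined by its first vertex, and that there are finitely many orbits of pairs at each distance. We know of no substitute for these facts in a general CAT(0) space.

\begin{question}
Is an exact CAT(0) group bi-exact if and only if $\FF_2\times\ZZ$ does not embed quasi-isometrically into it?
\end{question}

\end{document}
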